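\documentclass[12pt,leqno]{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem{qes}{Question}

\newcommand{\Aa}{\mathfrak A}
\newcommand{\Mm}{\mathfrak M}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Ls}{L^{*}}
\newcommand{\ZF}{\mathrm{ZFC}^{*}}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\Qed}{\hfill\mbox{$\Box$}\bigskip}

\begin{document}

\title{Keisler's logic consistently has an axiomatizable, countably
compact extension with Craig interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We define an extension of first-order logic with the quantifier
``there are uncountably many''. We prove that, once uncountably many
Cohen reals have been added to the universe, this extension is
countably compact and recursively axiomatizable, and has the Craig
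interpolation and Beth definability properties. Thus an old question
of abstract model theory consistently has a positive answer.
\end{abstract}

\section{Introduction}\label{intro-sec}

In first-order logic FO, auxiliary relation symbols can be eliminated
from arguments and from definitions. The Craig interpolation property
CIP says that whenever a sentence $\varphi$ implies a sentence
$\psi$, some sentence $\theta$ of their common vocabulary satisfies
$\varphi\models\theta\models\psi$. Its best known consequence is the
Beth definability property BDP: a relation that is uniquely
determined by axioms in which it occurs is defined by a formula in
which it does not occur. The weak Beth property wBDP demands this
only of axioms that have a solution in every model.

These properties are easily lost when we move away from FO. Below FO,
the two-variable fragment loses BDP, although Andr\'eka and N\'emeti
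\cite{AN} proved that it keeps wBDP. Above FO the standard example,
also discussed in \cite{AN}, is the logic $L(Q)$ with the quantifier
``there are uncountably many''. It is countably compact, and Keisler
\cite{Keis} gave a simple complete axiom system for it. However, it
has neither CIP nor BDP \cite{Frie}. Mekler and Shelah \cite{MeSh}
showed that it consistently has wBDP.

Passing to wBDP lowers the demand on the logic. One may try instead
to enlarge the logic until the missing interpolants and definitions
are there. Second-order logic supplies them, but at the price of
compactness and completeness. Does $L(Q)$ have a countably compact,
or an axiomatizable, extension with CIP? This question dates from the
1970s and is usually attributed to Feferman. It motivated a good part
of the theory collected in \cite{BF}.

Several candidates have been examined. The $\Delta$-closure of $L(Q)$
is countably compact, but it is designed to separate only
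complementary projective classes \cite{MSS}. Stationary logic is
countably compact and axiomatizable \cite{Sh75,BKM}, but it does not
have BDP \cite{MaSh}. The same is true of Magidor--Malitz logic under
$\diamondsuit$ \cite{MM,Badg}. Away from $L(Q)$, Shelah found a
compact logic with BDP but without CIP \cite{Sh85}, and infinitary
logics with CIP but without countable compactness \cite{Sh12}.
V\"a\"an\"anen's recent survey \cite{Vaan} records that no proper
extension of FO at all was known to have both countable compactness
and CIP.

In this paper we show that the question consistently has a positive
answer. We define, in ZFC, an extension $\Ls$ of $L(Q)$ by a
recursive list of generalized quantifiers. We prove that in any model
of set theory obtained by adding uncountably many Cohen reals, $\Ls$
is countably compact, is recursively axiomatizable, and has CIP and
BDP (Theorem~\ref{main-thm}). This is a consistency result, not a
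theorem of ZFC. It is compatible with GCH and also with a large
continuum. In ZFC alone we prove that $\Ls$ contains an interpolant
for every valid implication of $L(Q)$ (Theorem~\ref{zfc-thm}).

The idea is to compare two structures by a back-and-forth procedure
whose positions are uncountable families of tuples. Besides adding an
element, one may \emph{duplicate} a family, that is, pass to the
family of pairs of its members. This is just what a $\Delta$-system
argument does with finite forcing conditions. Consequently, if two
structures cannot be told apart by the procedure, then the matching
pairs of positions form a ccc forcing, in fact Cohen forcing, and a
generic filter glues the two structures together. The new quantifiers
speak about all families in the generic extension, and the main work
is to show that they keep their values in the glued model
(Lemma~\ref{truth-lem}).

Section~\ref{pos-sec} introduces positions and the logic $\Ls$.
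Section~\ref{gen-sec} constructs the generic models
(Theorem~\ref{gen-thm}). Section~\ref{main-sec} derives compactness,
completeness and interpolation from them, and ends with remarks on
related work and two questions.

\section{Positions and the logic $\Ls$}\label{pos-sec}

For set theory we follow \cite{Jech}. Vocabularies consist of
relation symbols of positive rank, and structures are nonempty.

For a finite linear order $u$, let $[\omega_1]^u$ be the set of
strictly increasing maps $u\to\omega_1$. We call these maps
\emph{points} and their values \emph{coordinates}. A point \emph{lies
in} a club $C\subseteq\omega_1$ if all its coordinates do. A set
$X\subseteq[\omega_1]^u$ is \emph{stationary} if for every club some
point of $X$ lies in it, and \emph{null} otherwise. When $u$ is
empty, the set consisting of the empty point is stationary. If $u$ is
$u_0$ followed by $u_1$ and $c\in[\omega_1]^{u_0}$, we write
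$X_c=\{b : c\cat b\in X\}$. The following facts are standard.

\begin{lem}\label{stat-lem}
Let $X\subseteq[\omega_1]^u$, where $u$ is $u_0$ followed by $u_1$.
\begin{description}
\item[(i)] Countable unions of null sets are null. If $u\subseteq
u'$, then restriction to $u$ maps stationary subsets of
$[\omega_1]^{u'}$ to stationary sets, and the preimage of $X$ is
stationary iff $X$ is.
\item[(ii)] $X$ is stationary iff $\{c : X_c\mbox{ is
stationary}\}$ is stationary.
\item[(iii)] Let $X$ be stationary and $u_1\ne\emptyset$, and let
$\delta(a)$ be the first coordinate of $a$ in $u_1$. Let $\langle
H_\alpha:\alpha<\omega_1\rangle$ be a continuous increasing chain of
countable sets, and assume $h(a)\in H_{\delta(a)}$ for $a\in X$.
Then, on some stationary subset of $X$, $h(a)$ depends only on
$a|u_0$.
\end{description}
\end{lem}

\noindent{\bf Proof.} For (i), note that countable intersections of
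clubs are clubs, and that a point whose coordinates are limit points
of $C$ extends to a point on $u'$ lying in $C$.

In (ii), the direction from right to left is clear. Conversely,
assume that the set on the right is null, as witnessed by $C$. For
each $c$ lying in $C$ choose a club witnessing that $X_c$ is null.
The diagonal intersection of these clubs, intersected with $C$,
witnesses that $X$ is null.

For (iii), fix $c$ with $X_c$ stationary. By (ii) there are
stationarily many limit ordinals $\delta$ with $X_{c\cat\delta}$
stationary. For each of them, $h$ has a constant value $h_\delta\in
H_\delta$ on a stationary part of $X_{c\cat\delta}$, by (i). By
Fodor's lemma and (i), $h_\delta$ is the same for stationarily many
$\delta$. Now put the pieces together by (ii). \Qed

\begin{Def}[position]\label{pos-def}
A \emph{format} is a finite linear order of \emph{blocks}, whose
least element is called the \emph{base}, together with a finite set
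of \emph{variables}, each attached to one block. A \emph{position}
$P$ of this format in a structure $\Aa$ consists of
\begin{description}
\item{(i)} a finite linear order $u$ of \emph{levels}, cut into
consecutive nonempty intervals, one for each block other than the
base,
\item{(ii)} a stationary set $X\subseteq[\omega_1]^u$, the set of
\emph{points of $P$}, and
\item{(iii)} for each variable $x$, a function $x^P:X\to A$ that
depends only on the coordinates in the block of $x$ and in earlier
blocks.
\end{description}
A position $P'$ \emph{extends} $P$ if the blocks, variables and
levels of $P$ are among those of $P'$, arranged in the same way, and
for each point $a$ of $P'$ the restriction $a|u$ is a point of $P$
with $x^{P'}(a)=x^P(a|u)$ for all variables $x$ of $P$. An extension
of the same format is a \emph{refinement}. \Qed
\end{Def}

Variables attached to the base are constant. A refinement may put new
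levels anywhere inside a block, so the number of levels is not
bounded in terms of the format. The names of blocks, variables and
levels play no role, and we rename them freely. The \emph{trivial}
format has only the base and no variables. Each structure has exactly
one position of this format, its \emph{trivial position}.

Let $i$ be a block of $P$ other than the last one. Write the points
of $P$ as $c\cat b$, where $b$ consists of the coordinates in the
blocks after $i$. The \emph{duplicate of $P$ above $i$} is obtained
by appending a copy of the blocks after $i$, together with their
levels and variables. Its points are the increasing sequences
\[ c\cat b\cat b'\qquad\mbox{with}\qquad c\cat b\in X\mbox{ and
}c\cat b'\in X. \]
At such a point an old variable $x$ takes the value $x^P(c\cat b)$,
and its copy $x'$, if it has one, takes the value $x^P(c\cat b')$.
This set of points is stationary by Lemma~\ref{stat-lem}(ii), so the
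duplicate is a position. It extends $P$ in two ways. We call $c\cat
b$ and $c\cat b'$ the two \emph{restrictions} of $c\cat b\cat b'$.

\begin{Def}[moves]\label{move-def}
A \emph{move} $\mu$ for a format $\pi$ is one of the following:
\begin{description}
\item{(i)} adding a new variable to a given block,
\item{(ii)} inserting a new block, without variables, right after a
given block,
\item{(iii)} duplicating above a given block other than the last one.
\end{description}
The resulting format is denoted by $\mu\pi$. Let $P$ have format
$\pi$. In cases (i) and (ii), a \emph{$\mu$-successor} of $P$ is an
extension of $P$ of format $\mu\pi$. In case (iii), it is a
refinement of the duplicate of $P$. \Qed
\end{Def}

Each format has finitely many moves, and each position has a
$\mu$-successor for every move $\mu$. A refinement of a
$\mu$-successor of $P$ is a $\mu$-successor of $P$. So is a
$\mu$-successor of a refinement of $P$, because the duplicate of a
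refinement refines the duplicate.

\begin{Def}[types]\label{type-def}
Let $\Aa$ have a finite vocabulary. By recursion on $r<\omega$ we
define the \emph{$r$-pure} positions in $\Aa$ and their
\emph{$r$-types}.
\begin{description}
\item{(i)} $P$ is $0$-pure if the values of its variables satisfy the
same atomic formulas at all of its points. The set of these formulas
is its $0$-type.
\item{(ii)} For any position $P$, let $S^\mu_r(P)$ be the set of
$r$-types of the $r$-pure $\mu$-successors of $P$.
\item{(iii)} $P$ is $(r+1)$-pure if it is $r$-pure and
$S^\mu_r(P')=S^\mu_r(P)$ for all moves $\mu$ and all refinements $P'$
of $P$. Its $(r+1)$-type $\theta$ consists of its $r$-type
$\theta^-$ and the sets $\theta(\mu)=S^\mu_r(P)$. \Qed
\end{description}
\end{Def}

Given the vocabulary, the format and $r$, there are only finitely
many objects of the form of an $r$-type, and we can list them
effectively.

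\begin{lem}\label{pure-lem}
A refinement of an $r$-pure position is $r$-pure and has the same
$r$-type. Every position has an $r$-pure refinement.
\end{lem}

\noindent{\bf Proof.} The first statement follows from the definition
by induction. For $r=0$, the second follows from
Lemma~\ref{stat-lem}(i). For $r+1$, choose among the $r$-pure
refinements $P'$ of the given position one for which
$\sum_\mu|S^\mu_r(P')|$ is least. The sets $S^\mu_r$ can only shrink
under refinement, so $P'$ is $(r+1)$-pure. \Qed

In particular, the trivial position of $\Aa$ is $r$-pure for all $r$.
We call its $r$-type the \emph{$r$-type of $\Aa$}.

\begin{Def}[the logic $\Ls$]\label{logic-def}
Let $\sigma$ have the form of an $r$-type for the trivial format and
a vocabulary $\{R_1,\dots,R_n\}$. The formula
\[ Q_\sigma\, x,\bar y_1,\dots,\bar y_n\,
(\psi_0(x),\psi_1(\bar y_1),\dots,\psi_n(\bar y_n)) \]
says that the set defined by $\psi_0$ is nonempty and that this set,
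with the restrictions of the relations defined by
$\psi_1,\dots,\psi_n$, is a structure of $r$-type $\sigma$. The
$\psi_i$ may have further free variables. The logic $\Ls$ is FO with
all the quantifiers $Q_\sigma$. \Qed
\end{Def}

Thus $\Ls$ is generated by relativizable Lindstr\"om quantifiers, and
so it is closed under substitution and relativization. Its formulas
are finite and its syntax is recursive.

\begin{thm}\label{ext-thm}
$\Ls$ extends $L(Q)$.
\end{thm}

\noindent{\bf Proof.} Let $A$ be a nonempty set, regarded as a
structure of the empty vocabulary. Starting from its trivial
position, take a $2$-pure successor by inserting a block. Then take a
$1$-pure successor $P$ by adding a variable $x$ to this block.
Finally, take a $0$-pure successor by duplicating above the base. The
$3$-type of $A$ determines whether this can be done so that $x\ne x'$
holds at the end.

If $A$ is countable, then $P$ has a refinement on which $x$ is
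constant. Since $P$ is $1$-pure, only $x=x'$ can occur. If $A$ is
uncountable, let $x$ be an injective function of one coordinate, and
refine to get a $1$-pure $P$. Then $x\ne x'$ at all points of the
duplicate. So $Q$ is a finite disjunction of quantifiers $Q_\sigma$.
\Qed

\section{Generic models of $\Ls$}\label{gen-sec}

Fix a finite part $\ZF$ of ZFC that suffices to define satisfaction
for $\Ls$ and to prove the facts about positions used in this paper.
Let $N$ be a model of $\ZF$, not necessarily well-founded. A
\emph{structure of $N$} for a countable vocabulary is a set of $N$
together with an interpretation in $N$ of each symbol. A formula
$\varphi$ contains only finitely many symbols, so $N$ assigns to it a
relation $\varphi^N$ on such a structure.

Let $\tau$ be a finite vocabulary and let $U\notin\tau$ be a unary
symbol. The \emph{$U$-part} of a structure is its $\tau$-reduct
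restricted to the interpretation of $U$. We assume that the latter is
nonempty.

\begin{thm}\label{gen-thm}
Let $N$ be a countable model of $\ZF$, and let $\Mm_1,\Mm_2$ be
structures of $N$ for countable vocabularies containing
$\tau\cup\{U\}$. Assume that, for some nonstandard natural number $r$
of $N$, their $U$-parts have the same $r$-type in $N$. Then in every
extension of the universe by $\aleph_1$ Cohen reals there are
structures $\Mm^G_1,\Mm^G_2$ of size at most $\aleph_1$, with
isomorphic $U$-parts, such that $\Mm^G_\ell$ satisfies exactly those
$\Ls$-sentences that $\Mm_\ell$ satisfies in $N$.
\end{thm}

Satisfaction in $\Mm_\ell^G$ is meant in the real sense, computed in
the extension. The proof of Theorem~\ref{gen-thm} takes up the rest
of this section. We define a forcing, and then prove four lemmas
about it.

Let $I=\omega_1\times\QQ$, ordered lexicographically, where
$\omega_1$ is the real one. Let $o$ be a new element below all of
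$I$. The blocks of our conditions will be the base $o$ and elements
of $I$. Their variables will be triples $(i,e,n)$ with $i\in
I\cup\{o\}$, $e\in\{0,1,2\}$ and $n<\omega$. Such a variable is
attached to the block $i$ and has \emph{kind} $e$. For $\ell=1,2$,
the variables of kind $0$ or $\ell$ are called the
\emph{$\ell$-variables}. A format is a really finite object of which
only the arrangement matters, so $N$ can speak about positions of any
such format.

\begin{Def}[condition]\label{cond-def}
A \emph{condition} $p$ consists of a format as above and of two
\emph{sides} $p^1,p^2$ that satisfy the following in $N$.
\begin{description}
\item{(i)} $p^\ell$ is a position in $\Mm_\ell$ with the blocks and
the $\ell$-variables of $p$. Its levels in a block $i$ are pairs
$(i,q)$, where $q$ is a rational of $N$, and they are ordered by $q$.
\item{(ii)} The variables of kind $0$ take values in $U$. If the
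other variables are forgotten, then $p^1$ and $p^2$, as positions in
the $U$-parts, are $r$-pure and have the same $r$-type, for some
nonstandard $r$.
\end{description}
We put $q\le p$ if $q^\ell$ extends $p^\ell$ for $\ell=1,2$, this
time without any renaming. The set of conditions is $\PP$. \Qed
\end{Def}

By hypothesis, the two trivial positions form a condition. The
rationals of $N$ are dense and have no endpoints, so new levels can
always be given names as required in (i). A \emph{copy} of $p$ is
obtained by replacing its blocks other than $o$ by other elements of
$I$, in the same order, and renaming variables and levels
accordingly. Copies of one condition are said to have the same
\emph{shape}. Since $N$ is countable, there are only countably many
shapes.

\begin{lem}[Extension lemma]\label{extend-lem}
Let $p$ be a condition and $\ell\in\{1,2\}$.
\begin{description}
\item[(i)] If $p^\ell$ is replaced by a refinement, or by an
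extension with one new variable of kind $\ell$, then the result is a
condition.
\item[(ii)] Let $\mu$ add a variable of kind $0$, insert a block, or
duplicate. Let the new blocks be any elements of $I$ that come in the
right order. Let $P$ be a $\mu$-successor of $p^\ell$ in $N$ whose
variables of kind $0$ take values in $U$. Then there is a condition
$q\le p$ such that $q^\ell$ refines $P$ and $q^{3-\ell}$ is a
$\mu$-successor of $p^{3-\ell}$.
\end{description}
\end{lem}

\noindent{\bf Proof.} Part (i) follows from Lemma~\ref{pure-lem}. For
(ii), let $r$ be as in Definition~\ref{cond-def}. Work in $N$ and
forget the variables of kinds $1$ and $2$. Refine $P$ to an
$(r-1)$-pure position. Its type belongs to $S^\mu_{r-1}(p^\ell)$,
which equals $S^\mu_{r-1}(p^{3-\ell})$. So $p^{3-\ell}$ has an
$(r-1)$-pure $\mu$-successor of the same type. On both sides, restore
the forgotten variables and their copies by composing with the
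restriction maps. Since $r-1$ is nonstandard, we get a condition.
\Qed

When $\mu$ duplicates, $q$ also extends the copy of $p$ in which the
duplicated blocks are moved to their new places. This has the
following consequence.

\begin{lem}[Copy lemma]\label{copy-lem}
Let $t\le q$. Let $q'$ be a copy of $q$ obtained by moving a final
segment of its blocks to places above all the blocks of $t$. Then $t$
and $q'$ are compatible.
\end{lem}

\noindent{\bf Proof.} Let $j$ be the first block that is moved. Apply
Lemma~\ref{extend-lem}(ii) to $t$, duplicating above the last block
of $t$ before $j$. As $I$ is dense and has no last element, we can
choose the new blocks so that the copies of the moved blocks of $q$
are the corresponding blocks of $q'$. The resulting condition extends
both $t$ and $q'$. \Qed

We use the following characterization of Cohen forcing, see
\cite{Kopp} or \cite[Chapter 30]{Jech}. Assume that a forcing is the
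union of a continuous increasing $\omega_1$-chain of countable
complete suborders, and that its Boolean completion has no countable
dense set below any condition. Then it is equivalent to adding
$\aleph_1$ Cohen reals.

\begin{lem}[Cohen lemma]\label{cohen-lem}
$\PP$ is equivalent to adding $\aleph_1$ Cohen reals.
\end{lem}

\noindent{\bf Proof.} For $0<\delta<\omega_1$, let $\PP_\delta$
consist of the conditions whose blocks other than $o$ are in
$\delta\times\QQ$. These sets are countable and form a continuous
chain with union $\PP$. Given $p\in\PP$, let $p^-\in\PP_\delta$ be a
copy of $p$ obtained by moving down the blocks outside
$\delta\times\QQ$ and keeping the others fixed. Then $p^-$ extends
every member of $\PP_\delta$ that $p$ extends. Hence members of
$\PP_\delta$ that are compatible in $\PP$ are compatible in
$\PP_\delta$. By the Copy lemma, every $t\le p^-$ in $\PP_\delta$ is
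compatible with $p$. So $\PP_\delta$ is a complete suborder.

Let $D$ be a countable set of conditions below $p$. Choose $\delta$
with $D\cup\{p\}\subseteq\PP_\delta$, and choose $i\in I$ outside
$\delta\times\QQ$. In $N$, let $E$ be a stationary and co-stationary
subset of $\omega_1$. By the Extension lemma, $p$ has an extension
$p'$ such that, on side $1$, the coordinate at the level $(i,0)$ is
always in $E$. Each $d\in D$ has an extension in which this
coordinate is never in $E$, and such an extension is incompatible
with $p'$. So $D$ is not dense below $p$ in the Boolean completion.
\Qed

In particular, $\PP$ is ccc. So it preserves $\omega_1$, and each
club of the extension is forced to contain a club of the ground
model.

Let $G\subseteq\PP$ be generic over $V$. Let $R$ be a relation on
$M_\ell$ that belongs to $N$, and let $\bar x$ be a tuple of
$\ell$-variables. We say that $R(\bar x)$ \emph{holds in $G$} if, for
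some $p\in G$, the values of $\bar x$ at all points of $p^\ell$ are
in $R$. The Extension lemma shows that any block and any variable can
be added to a condition. Together with genericity, it also gives the
following facts.
\begin{description}
\item{(G1)} Exactly one of $R(\bar x)$ and $\lnot R(\bar x)$ holds in
$G$. Whatever follows in $N$ from finitely many statements holding in
$G$ also holds in $G$.
\item{(G2)} If $\exists y\,R(\bar x,y)$ holds in $G$, then $R(\bar
x,y)$ holds in $G$ for some variable $y$ of kind $\ell$.
\item{(G3)} If $U(x)$ holds in $G$, then $x=y$ holds in $G$ for some
variable $y$ of kind $0$.
\end{description}
For (G2), choose in $N$ a witness at each point, and attach the new
variable to the last block of the condition. For (G3), attach a new
variable of kind $0$ to the block of $x$ and give it the values of
$x$.

Let $\Mm^G_\ell$ consist of the $\ell$-variables, where $x$ and $y$
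are identified if $x=y$ holds in $G$. A basic relation is true of a
tuple if it holds in $G$. By (G3), the elements of the $U$-part are
just those named by variables of kind $0$. The two sides of a
condition have the same $0$-type in these variables. Hence the
$U$-parts of $\Mm^G_1$ and $\Mm^G_2$ are isomorphic.

\begin{lem}[Truth lemma]\label{truth-lem}
Let $\varphi$ be an $\Ls$-formula in the vocabulary of $\Mm_\ell$,
and let $\bar z$ be $\ell$-variables. Then $\Mm^G_\ell\models
\varphi(\bar z)$ in $V[G]$ iff $\varphi^N(\bar z)$ holds in $G$.
\end{lem}

\noindent{\bf Proof of Lemma~\ref{truth-lem}.} We use induction on
$\varphi$, for all generic filters at once. The first-order steps
follow from (G1) and (G2). So assume that $\varphi(\bar z)$ is
obtained by applying $Q_\sigma$ to $\psi_0,\dots,\psi_n$. Let $\Aa$
be the structure that these formulas define in $\Mm^G_\ell$ with the
parameters $\bar z$. In $N$, let $\Aa_{\bar m}$ be the structure that
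they define in $\Mm_\ell$ with parameters $\bar m$. If the universe
of $\Aa$ is empty, then $\lnot\exists x\,\psi_0^N$ holds in $G$ by
the induction hypothesis and (G2), and both sides of the lemma are
false. So we may assume that $\exists x\,\psi^N_0$ holds in $G$.

We are going to compare the real positions in $\Aa$ with the
positions that $N$ sees in the $\Aa_{\bar m}$. A single block of a
real position will correspond to a whole group of blocks of a
condition.

Let $\pi$ be a format with blocks $0<1<\dots<k$ and variables
$x_1,\dots,x_m$. A \emph{plan} for $\pi$ is a condition $p$ together
with a division of its blocks into consecutive nonempty \emph{groups}
$g_0<\dots<g_k$ and a \emph{list} $y_1,\dots,y_m$ of $\ell$-variables
of $p$, such that
\begin{description}
\item{(a)} the $\bar z$ are variables of $p$ attached to blocks in
$g_0$,
\item{(b)} if $x_j$ is attached to $i$, then $y_j$ is attached to a
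block in $g_0\cup\dots\cup g_i$,
\item{(c)} at each point of $p^\ell$, the structure $\Aa_{\bar m}$
given by the values $\bar m$ of $\bar z$ is nonempty and contains the
values of the $y_j$.
\end{description}
The shape of a plan includes its groups and its list.

Work in $N$, and let $X$ be the set of points of $p^\ell$. Let $c$ be
a point on the levels of $g_0$ such that $X_c$ is stationary. Then
$c$ determines the values $\bar m$ of $\bar z$, and we get a position
of format $\pi$ in $\Aa_{\bar m}$. Its set of points is $X_c$, its
block $i$ consists of the levels of all the blocks in $g_i$, and its
variable $x_j$ takes the values of $y_j$. We call this position the
\emph{fibre} of $p$ over $c$. By Lemma~\ref{stat-lem}(ii), fibres
exist over stationarily many $c$. We say that the plan \emph{has
$r$-type} $\rho$ if all its fibres are $r$-pure of type $\rho$. From
now on $r$ is standard, so $r$-types in $N$ are real $r$-types. We
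need three facts about plans.
\begin{description}
\item{(P1)} Let $q\le p$ be plans with the same list, and let each
group of $q$ contain the corresponding group of $p$. If $p$ has
$r$-type $\rho$, then so does $q$.
\item{(P2)} Each plan has an extension, with the same groups and
list, that has an $r$-type.
\item{(P3)} Let $p$ have $(r+1)$-type $\theta$, let $\mu$ be a move
for $\pi$, and let $\rho\in\theta(\mu)$. Then there is a plan $q\le
p$ for $\mu\pi$ that has $r$-type $\rho$ and is of the following
form. If $\mu$ adds a variable, then $q$ has the groups of $p$ and
one more entry in its list. If $\mu$ inserts a block, then $q$ has
one more group, consisting of a single block. If $\mu$ duplicates
above $i$, then the groups after $g_i$ and the corresponding list
entries are repeated at the end, and $q$ also extends the copy of $p$
in which these groups are moved to their new places.
\end{description}

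Statement (P1) holds because each fibre of $q$ refines a fibre of
$p$. We prove (P2) and (P3) together, working in $N$. For each fibre
of $p$ choose an $r$-pure refinement in the case of (P2), and an
$r$-pure $\mu$-successor of type $\rho$ in the case of (P3). Name the
new levels as levels of blocks in the appropriate groups. There are
countably many possibilities for the set of levels and for the type,
so these are the same for a stationary set of $c$. For such $c$, form
all increasing sequences $c\cat b$ with $b$ a point of the position
chosen over $c$. By Lemma~\ref{stat-lem}(ii) we get a stationary set.
With the unlisted variables defined through the restriction maps, it
is a position $P$ in $\Mm_\ell$.

In the case of (P2), $P$ refines $p^\ell$. In the case of (P3), where
$\mu$ acts at the block $i$, the position $P$ is a successor of
$p^\ell$ for the corresponding move at the last block of $g_i$. If
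this move adds a variable, we let the variable have kind $\ell$. In
all cases, the Extension lemma gives a condition $q\le p$ such that
$q^\ell$ refines $P$. The fibres of $q$ refine the chosen positions,
and so they have the required type. This proves (P2) and (P3).

Now let $X$ be the set of points of a real position of format $\pi$.
For $a\in X$ and $1\le i\le k$, let $\delta_i(a)$ be the first
coordinate of $a$ in block $i$. Put $\delta_0(a)=0$ and
$\delta_{k+1}(a)=\omega_1$. The \emph{$i$-th interval} of $a$ is
$[\delta_i(a),\delta_{i+1}(a))\times\QQ$, with $o$ added when $i=0$.
A plan is \emph{placed at $a$} if each group $g_i$ is contained in
the $i$-th interval of $a$. A \emph{system} on $X$ is a family
$\langle p_a:a\in X\rangle$ of plans of one shape such that $p_a$ is
placed at $a$, and the group $g_i$ of $p_a$ depends only on the
coordinates of $a$ in the blocks up to $i$. In particular, $g_0$ is
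constant. A system has $r$-type $\rho$ if its members do. The next
two facts hold both in $V$ and in $V[G]$.
\begin{description}
\item{(S1)} If a plan $p_a$ is placed at $a$ for each $a\in X$, then
these plans form a system on some stationary subset of $X$.
\item{(S2)} Let $\langle p_a:a\in X\rangle$ be a system, and let $Y$
be the set of points of a refinement or a successor of the position.
Then the following holds for all $b\in Y$ outside a null set. If $a$
is the restriction of $b$, or one of its two restrictions in the case
of duplication, then each group of $p_a$ is contained in the interval
of $b$ for the corresponding block.
\end{description}

For (S1), first make the shape constant, and then apply
Lemma~\ref{stat-lem}(iii) to $g_0,\dots,g_{k-1}$ in turn. In (S2),
the lower bounds hold because a block of $b$ contains the
corresponding block of $a$. For the upper bounds, consider the
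ordinals $\delta$ such that, for all $a$ and $i$, the group $g_i$ of
$p_a$ is below $\{\delta\}\times\QQ$ whenever the coordinates of $a$
in the blocks up to $i$ are below $\delta$. These ordinals contain a
club, since $g_i$ depends on those coordinates only. Every $b$ lying
in this club is as required.

We say that a position $P$ in $\Aa$ \emph{follows} a system $\langle
p_a\rangle$ on its set of points if, for each point $a$, we have
$p_a\in G$ and $x_j^P(a)$ is the element named by the $j$-th entry in
the list of $p_a$. We prove the following by induction on $r$, for
all formats.
\[\tag{$*$}\begin{array}{l}
\mbox{If $P$ follows a system of $r$-type $\rho$,}\\
\mbox{then $P$ is $r$-pure of type $\rho$ in $V[G]$.}
\end{array}\]

Let $r=0$, and let $a$ be a point of $P$. The points of $p_a^\ell$
that belong to no fibre form a null set in $N$, and they can be
discarded from any extension of $p_a$. So the statement that the list
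of $p_a$ has atomic type $\rho$ in the structure defined by
$\psi_0^N,\dots,\psi_n^N$ holds in $G$. By the induction hypothesis
on the $\psi_i$, the values of $x_1,\dots,x_m$ at $a$ have atomic
type $\rho$ in $\Aa$.

Assume $(*)$ for $r$, and let $P$ follow a system $\langle p_a:a\in
X\rangle$ of $(r+1)$-type $\theta$. Then $P$ is $r$-pure of type
$\theta^-$. It is enough to prove for every such $P$ that
\[\tag{e} S^\mu_r(P)=\theta(\mu)\qquad\mbox{for all moves $\mu$}.\]
Indeed, by (S2) every refinement $P'$ of $P$ has a refinement $P''$
that follows a system of the same shape. Then (e) applies to $P''$
too, and $S^\mu_r(P'')\subseteq S^\mu_r(P')\subseteq S^\mu_r(P)$
shows that $P$ is $(r+1)$-pure of type $\theta$.

We prove first that $S^\mu_r(P)\subseteq\theta(\mu)$. Let $R$ be an
$r$-pure $\mu$-successor of $P$, and let $Y$ be its set of points.
After discarding a null set, we may assume that all $b\in Y$ are as
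in (S2). If $\mu$ adds a variable $x$ to block $i$, choose a name for
each element of $\Aa$, and let $y_b$ be the name of $x^R(b)$. It
depends only on the coordinates of $b$ in the blocks up to $i$. So,
after discarding another null set, we may assume that $y_b$ is
attached to a block in one of the intervals $0,\dots,i$ of $b$. By
the induction hypothesis, $\psi^N_0(y_b,\bar z)$ holds in $G$.

For $b\in Y$ choose $q_b\in G$ that extends $p_a$ for the restriction
$a$ of $b$, or for both restrictions, and has a block in each
interval of $b$. Group its blocks by these intervals. Take its list
from the $p_a$, adding $y_b$ if $\mu$ adds a variable. By going far
enough in $G$ we make $q_b$ a plan for $\mu\pi$ placed at $b$. By
(P2) and genericity, we may also assume that $q_b$ has an $r$-type.

Each fibre of $q_b$ is a $\mu$-successor of a fibre of $p_a$. For the
first two kinds of move this is clear from $q_b\le p_a$. If $\mu$
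duplicates above $i$, then the plans at the two restrictions of $b$
have the same shape and share the groups $g_0,\dots,g_i$. Since $q_b$
extends both, each of its fibres refines the duplicate of a fibre of
$p_a$. So in all cases the $r$-type of $q_b$ belongs to
$\theta(\mu)$. By (S1), the $q_b$ form a system on a stationary set
$Y'\subseteq Y$. The restriction of $R$ to $Y'$ follows this system.
By $(*)$ for $r$, its $r$-type is in $\theta(\mu)$, and this is also
the $r$-type of $R$.

We prove next that $\theta(\mu)\subseteq S^\mu_r(P)$. Let
$\rho\in\theta(\mu)$. Choose names $\dot P,\dot X,\dot p_a$, and a
condition $s\in G$ forcing that $\dot P$ has the given format and
levels and follows the system $\langle\dot p_a:a\in\dot X\rangle$ of
the given shape. We show that every $s'\le s$ has an extension
forcing that $\dot P$ has a $\mu$-successor which follows a system of
$r$-type $\rho$. Then $P$ has such a successor, and $\rho\in
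S^\mu_r(P)$ by $(*)$ for $r$.

Work in $V$. Let $Z$ be the set of those $a$ for which some extension
of $s'$ forces $a\in\dot X$. Since $s'$ forces $\dot X\subseteq Z$,
the set $Z$ is stationary. For $a\in Z$ choose $q_a\le s'$ that
forces $a\in\dot X$, decides $\dot p_a$, and extends the condition so
decided. Group its blocks by the intervals of $a$, and give it the
list of $\dot p_a$. Then $q_a$ is a plan placed at $a$, and it has
$(r+1)$-type $\theta$ by (P1). By (S1) we can shrink $Z$ so that the
$q_a$ form a system.

We define a stationary set $Z^+$ of points for the format $\mu\pi$.
If $\mu$ adds a variable, take $Z$ itself. If $\mu$ inserts a block,
give this block one level and take the preimage of $Z$. If $\mu$
duplicates, take the duplicate of $Z$. In each case discard a null
set so that the conclusion of (S2) holds for $\langle q_a\rangle$ at
all points. Apply (P3), for $\mu$ and $\rho$, to one of the plans
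$q_a$, and let $q^+$ be the result. For $b\in Z^+$ let $q^+_b$ be the
copy of $q^+$ whose groups are those of $q_a$, where $a$ is the
restriction of $b$. In the case of duplication, the repeated groups
are taken from the second restriction. In the case of insertion, the
new block is $(\delta,0)$, where $\delta$ is the new coordinate of
$b$. Then $\langle q^+_b:b\in Z^+\rangle$ is a system of $r$-type
$\rho$, and $q^+_b\le q_a$ for each restriction $a$ of $b$.

Fix $b_0\in Z^+$. We claim that $q^+_{b_0}$ forces the set
\[ Y=\{b\in Z^+: q^+_b\in G\} \]
to be stationary. As $\PP$ is ccc, it is enough to consider clubs of
$V$. So let $C\in V$ be a club and let $t\le q^+_{b_0}$. Choose $b\in
Z^+$ lying in $C$ whose coordinates are so large that all groups of
$q^+_b$ other than $g_0$ are above all blocks of $t$. The plan
$q^+_b$ is obtained from $q^+_{b_0}$ by moving these groups. By the
Copy lemma, $t$ and $q^+_b$ are compatible, and a common extension
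forces $b\in Y$. This proves the claim.

Assume that $q^+_{b_0}\in G$. At $b\in Y$, give the variables of
$\mu\pi$ the values named by the list of $q^+_b$. These values are in
$\Aa$ by (c) and the induction hypothesis on $\psi_0$. They depend on
the right coordinates by (b) and the definition of a system. So we
have a position in $\Aa$ that follows $\langle q^+_b:b\in Y\rangle$.
For each restriction $a$ of a point $b\in Y$ we have $q_a\in G$.
Hence $a$ is a point of $P$, and the values of the variables of $P$
at $a$ are named by the list of $q_a$. Thus our position is a
$\mu$-successor of $P$. Since $q^+_{b_0}\le s'$, this is what we
wanted. Statements (e) and $(*)$ have been proved.

Finally, let $r$ be the rank of $\sigma$. By (P2) and genericity,
some $p\in G$ is a plan for the trivial format and has an $r$-type
$\rho$. All blocks of $p$ are in $g_0$, so this means that $\Aa_{\bar
m}$ has $r$-type $\rho$ in $N$ for the values $\bar m$ of $\bar z$ at
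all points of $p^\ell$. Thus $\varphi^N(\bar z)$ holds in $G$ iff
$\rho=\sigma$. The trivial position of $\Aa$ follows the system whose
only member is $p$. By $(*)$, the $r$-type of $\Aa$ is $\rho$, and so
$\Mm^G_\ell\models\varphi(\bar z)$ iff $\rho=\sigma$. \Qed

\noindent{\bf Proof of Theorem~\ref{gen-thm}.} By the Cohen lemma,
the given extension has the form $V[G]$ for a generic
$G\subseteq\PP$. There are $\aleph_1$ variables, so $\Mm^G_1$ and
$\Mm^G_2$ have size at most $\aleph_1$. We have seen that their
$U$-parts are isomorphic. It remains to apply the Truth lemma to
sentences. \Qed

\section{$\Ls$ is countably compact and axiomatizable, and has
interpolation}\label{main-sec}

We state interpolation in the form that allows extra elements as well
as extra relations. This form covers many-sorted vocabularies, too.

\begin{Def}\label{prop-def}
\begin{description}
\item{(i)} A logic is \emph{countably compact} if a countable set of
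its sentences has a model whenever all its finite subsets do. It is
\emph{recursively axiomatizable} if its valid sentences form a
recursively enumerable set.
\item{(ii)} Let $\tau$ be finite. A class of $\tau$-structures is
\emph{projective} if it consists of the $U$-parts of the models of a
sentence. A logic has the \emph{separation property} if for any two
disjoint projective classes there is a sentence of vocabulary $\tau$
that is true in all members of the first and false in all members of
the second.
\item{(iii)} We say that $V$ is a \emph{Cohen universe} if $V=W[H]$,
where $W$ is an inner model of ZFC and $H$ is generic over $W$ for
adding $\kappa$ Cohen reals, for some uncountable cardinal $\kappa$.
\Qed
\end{description}
\end{Def}

\begin{thm}\label{main-thm}
In a Cohen universe, the extension $\Ls$ of $L(Q)$ has the following
properties.
\begin{description}
\item[(i)] It is countably compact, and every satisfiable countable
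theory has a model of size at most $\aleph_1$.
\item[(ii)] It is recursively axiomatizable.
\item[(iii)] It has the separation property. Hence it has CIP, and it
has BDP for countable theories.
\end{description}
\end{thm}

\noindent{\bf Proof.} We note first that the conclusion of
Theorem~\ref{gen-thm} holds in $V$ itself, for all $N,\Mm_1,\Mm_2\in
V$ satisfying its hypotheses. These data are coded by a real, so we
may assume that they belong to $W[H|A]$ for a countable
$A\subseteq\kappa$ in $W$. Choose in $W$ a set
$B\subseteq\kappa\setminus A$ of size $\aleph_1$. Then $V$ is an
extension of $W[H|(\kappa\setminus B)]$ by $\aleph_1$ Cohen reals,
and we can apply Theorem~\ref{gen-thm} over this smaller model.

Let $T_1,T_2$ be countable $\Ls$-theories in vocabularies containing
$\tau\cup\{U\}$. We prove the following.
\begin{description}
\item{(J)} Assume that, for every $r<\omega$, any finite parts of
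$T_1$ and $T_2$ have models whose $U$-parts have the same $r$-type.
Then $T_1$ and $T_2$ have models of size at most $\aleph_1$ with
isomorphic $U$-parts.
\end{description}
Add to the language of set theory constants for the universes and
relations of two structures $\Mm_1,\Mm_2$, and a constant $r^*$.
Consider the first-order theory consisting of $\ZF$, the statements
``$\Mm_\ell\models\varphi$'' for $\varphi\in T_\ell$, the statement
that $r^*$ is a natural number and the two $U$-parts have the same
$r^*$-type, and the statements $r^*>n$ for $n<\omega$. Types and
satisfaction are computed correctly in $V_\lambda$ for every limit
ordinal $\lambda>\omega_1$. So, by the hypothesis of (J) and the
reflection theorem, each finite part of this theory holds in some
$V_\lambda$. Therefore the theory has a countable model $N$, and
Theorem~\ref{gen-thm} yields (J).

For (i), let all finite subsets of a countable theory $T$ have
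models. Apply (J) with $\tau=\emptyset$, a new symbol $U$, and
$T_1=T_2=T\cup\{\forall x\,U(x)\}$.

For (ii), we show that a sentence $\varphi$ has a model iff $\ZF$ is
consistent with the statement ``$\varphi$ has a model''. From left to
right this follows from the reflection theorem. Conversely, assume
the consistency. Take a countable model $N$ with nonstandard natural
numbers in which $\varphi$ has a model $\Mm$. Apply
Theorem~\ref{gen-thm} with $\Mm_1=\Mm_2=\Mm$, expanded by a new
symbol $U$ for the whole universe. We get a real model of $\varphi$.
Thus $\varphi$ is valid iff $\ZF$ proves that $\lnot\varphi$ has no
model, and this condition is recursively enumerable.

For (iii), let $K_1,K_2$ be disjoint projective classes given by
sentences $\varphi_1,\varphi_2$. For $r<\omega$, let $\theta_r$ say
that the $r$-type of the structure is the $r$-type of some member of
$K_1$. It is a finite disjunction of sentences, each obtained by
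applying a quantifier $Q_\sigma$ to atomic formulas of vocabulary
$\tau$. Every $\theta_r$ is true in all members of $K_1$. If each
$\theta_r$ were true in some member of $K_2$, then (J), applied to
$\{\varphi_1\}$ and $\{\varphi_2\}$, would give a common member of
$K_1$ and $K_2$. So some $\theta_r$ separates the two classes.

To get CIP, assume $\varphi\models\psi$, and let $\tau$ be the common
vocabulary of $\varphi$ and $\psi$. The projective classes given by
$\varphi\land\forall x\,U(x)$ and $\lnot\psi\land\forall x\,U(x)$ are
disjoint, and a sentence separating them is an interpolant.

BDP now follows as usual. Let a countable theory $\Sigma(R)$ define
$R$ implicitly, and let $R'$ be a new symbol. By (i), there is a
finite conjunction $\chi(R)$ of members of $\Sigma(R)$ such that
\[ \chi(R)\land R(\bar c)\ \models\ \chi(R')\to R'(\bar c). \]
Here the new constants $\bar c$ are represented by unary relations
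that are singletons. An interpolant, with variables substituted for
$\bar c$, is an explicit definition of $R$. \Qed

Part of the argument needs no assumption on the universe.

\begin{thm}\label{zfc-thm}
In ZFC, every valid implication between sentences of $L(Q)$ has an
interpolant in $\Ls$. Hence every relation that is implicitly defined
by a countable $L(Q)$-theory has an explicit definition in $\Ls$.
\end{thm}

\noindent{\bf Proof.} Let $\varphi\models\psi$ in $L(Q)$, and define
the sentences $\theta_r$ as in the proof of CIP above. Assume that
none of them is an interpolant. The construction of $N$ in the proof
of (J) uses only ZFC. So Theorem~\ref{gen-thm} gives a model of
$\varphi\land\lnot\psi$ in a forcing extension. But
$\varphi\to\psi$ has a formal proof by Keisler's completeness theorem
\cite{Keis}, and therefore it is valid in the extension too. This is
a contradiction. The second statement follows as before, because
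$L(Q)$ is countably compact. \Qed

\bigskip
\noindent{\bf On some connections with earlier work.}

(1) In \cite{AN}, implicit definitions are brought under control by
passing to an equivalent model in which elements of the same type are
automorphic. This method is not available for $L(Q)$, which does not
have even the local homogeneity property \cite{Mild}. Generic models
take the place of such models here. Forcing was already used for a
definability problem about $L(Q)$ in \cite{MeSh}.

(2) The use of a nonstandard rank in a back-and-forth argument goes
back to Lindstr\"om \cite{Lind}. Shelah's logics in \cite{Sh12} also
obtain interpolation by taking the classes of a game equivalence as
sentences. Building a structure of size $\aleph_1$ from finite
approximations that can be duplicated over an initial segment is a
known technique, see \cite{Vell,HLS,Todo}. What is added here is that
duplication becomes a move of the logic itself, and that the
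resulting quantifiers are preserved in the generic model.

(3) $\Ls$ contains the binary quantifier of Magidor and Malitz
\cite{MM}. Consider a structure with one binary relation $R$ and the
three moves used in the proof of Theorem~\ref{ext-thm}. There is an
uncountable set all of whose pairs of distinct elements are in $R$
iff the $1$-pure position $P$ can be chosen so that all $0$-pure
refinements of its duplicate satisfy $x\ne x'\land R(x,x')\land
R(x',x)$. For the direction from right to left, note that the points
of the duplicate violating this formula form a null set, and choose
$\omega_1$ successive points of $P$ in a club witnessing this. So
$\Ls$ can speak about Suslin trees, and its set of valid sentences
depends on the underlying set theory. By the proof of
Theorem~\ref{main-thm}(ii), this set is the same in all Cohen
universes.

\bigskip

Magidor--Malitz logic is countably compact under $\diamondsuit$, and
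this suggests the first question below. The second one arises because
our positions are families of elements, not of countable sets.

\begin{qes}
Does the conclusion of Theorem~\ref{main-thm} follow from
$\diamondsuit$, or at least from $V=L$?
\end{qes}

\begin{qes}
Is it consistent that stationary logic has a countably compact
extension with CIP?
\end{qes}

\end{document}
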